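\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm,mathabx}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HM}{\widecheck{HM}_{\bullet}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\spc}{\mathfrak{s}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{A Small Exotic $\R^{4}$ as a Leaf of Codimension One Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Certain exotic smoothings of $\R^{4}$ are known not to occur as leaves of $C^{2}$ codimension one foliations of compact manifolds. The obstruction says nothing about the small ones, that is, those which are open subsets of the standard $\R^{4}$.

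We construct a small exotic $\R^{4}$ which is a leaf of a smooth codimension one foliation on every closed five manifold. Its smooth structure is detected by the naturality of the monopole contact invariant under symplectic cobordisms.

We also find two topologically conjugate real analytic foliations of $S^{3}\times T^{2}$, each with a single compact leaf. All the remaining leaves are standard copies of $\R^{4}$ in one foliation and exotic copies in the other.
\end{abstract}

\maketitle

\section{The Main Results and Some Applications}

A codimension one foliation divides a closed manifold into immersed hypersurfaces, its leaves. A non-compact leaf has to accumulate somewhere, and this imposes some recurrence on its topology. The problem of deciding which open manifolds are leaves goes back to Sondow \cite{So}. Every open surface is one \cite{CC}, while in each dimension at least three there are manifolds which are not even homeomorphic to a leaf \cite{Gh,INTT}.

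For leaves of dimension four the problem has a purely smooth side. The standard $\R^{4}$ is a leaf of the Reeb foliation of $D^{4}\times S^{1}$, so there is no topological obstruction to realizing an \textbf{exotic $\R^{4}$}, meaning a smooth manifold homeomorphic but not diffeomorphic to $\R^{4}$. Meni\~no Cot\'on and Schweitzer \cite{MS1,MS2} began the study of the resulting \textit{realization question}: can an exotic $\R^{4}$ be a leaf of a codimension one foliation of a compact manifold? They showed that certain exotic $\R^{4}$'s are not leaves of any such $C^{2}$ foliation. Their argument relies on Taylor's invariant \cite{Ta}. This invariant vanishes when the exotic $\R^{4}$ is \textbf{small}, by which we mean diffeomorphic to an open subset of the standard $\R^{4}$. Our main result answers the realization question with a small example.

\begin{thm}\label{thm:main}
There is a small exotic $\R^{4}$, denoted $\cR$, with the following property. Let $\cF$ be a $C^{\infty}$ codimension one foliation of a closed five manifold. Then $\cF$ can be modified in a tubular neighborhood of a closed transversal, without changing the homotopy class of its tangent plane field, into a $C^{\infty}$ foliation which has a non-empty open set filled by leaves diffeomorphic to $\cR$.
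\end{thm}

On one particular five manifold we can make all the leaves but one exotic, and we can compare the foliation with a standard twin. Write $(z,t,\theta)$ for a point of $S^{3}\times S^{1}\times S^{1}$, where $S^{1}=\R/2\pi\Z$. A polynomial on $S^{3}\times S^{1}$ will mean a real polynomial in $z\in\R^{4}$, $\cos t$ and $\sin t$.

\begin{thm}\label{thm:analytic}
There are polynomials $s,s'$ on $S^{3}\times S^{1}$ such that, for every irrational number $a$, the one forms
\[
\Omega=s\,(d\theta+a\,dt)+ds,\qquad\Omega'=s'\,(d\theta+a\,dt)+ds'
\]
define real analytic foliations $\cF,\cF'$ of $S^{3}\times S^{1}\times S^{1}$ with these properties:

a) Each foliation has exactly one compact leaf.

b) Every other leaf of $\cF$ is diffeomorphic to $\cR$, and every other leaf of $\cF'$ is diffeomorphic to the standard $\R^{4}$.

c) Some homeomorphism of $S^{3}\times S^{1}\times S^{1}$ carries the leaves of $\cF$ to the leaves of $\cF'$.
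\end{thm}

The earlier positive statements that we know of require an exotic four sphere. As observed in \cite{MS1}, if $S$ is such a sphere, then inserting a Reeb component in $S\times S^{1}$ produces leaves diffeomorphic to $S$ minus a point. Exotic four spheres have recently been proposed, and \cite{Cond} works out consequences conditional on that proposal. One of them is that the universal cover of $T^{4}\#S$ is exotic, and this cover can be made into a leaf by suspension.

Our theorems do not depend on the existence of exotic spheres, and $\cR$ cannot arise from either construction. Both of them give manifolds exhausted by compact regions with boundary $S^{3}$, whereas $\cR$ has a compact subset which no smoothly embedded three sphere encloses (Proposition \ref{prop:exotic}).

This last property comes from the work of Echeverria \cite{Ec}. Extending the argument of Mrowka and Rollin \cite{MR}, in which a symplectic cone is dilated until the solutions no longer see what lies beyond it, he showed that every strong symplectic cobordism pulls back the contact invariant of its convex end to that of its concave end. A single computation on one contact manifold therefore controls all the symplectic cobordisms that start there, however large they are. We apply this to the infinitely many stages of an exhaustion of $\cR$.

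Several of the other ingredients are adapted from earlier work. The first small exotic $\R^{4}$'s were built from ribbon disk complements and Casson handles \cite{DF,BG}, and Gompf \cite{Go} put Stein structures on some of them. Our building block is modeled on those examples. Gadgil \cite{Ga} was the first to detect exotic $\R^{4}$'s by applying Floer theory to a symplectic end, and his invariant was developed further in \cite{EHL}. Comparing two fillings by means of a Legendrian knot that is slice in only one of them is the method of Akbulut and Matveyev \cite{AM}, whose Floer theoretic form appears in \cite{AK}. Mark and Tosun \cite{MT} used Echeverria's theorem to obstruct symplectic embeddings into $\R^{4}$. What we add is a way to close up the infinite construction into a compact manifold, so that it can be fitted into a foliation.

Here are two applications.

\begin{cor}
On a closed five manifold, every field of tangent hyperplanes is homotopic to the tangent field of a $C^{\infty}$ foliation which has $\cR$ as a leaf. In particular, every closed five manifold, including $S^{5}$, carries such a foliation.
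\end{cor}

\begin{proof}
Thurston \cite[Theorem 1]{Th} proved that every hyperplane field on a closed manifold is homotopic to the tangent field of a $C^{\infty}$ foliation. Apply Theorem \ref{thm:main} to that foliation. Hyperplane fields exist because the Euler characteristic vanishes in odd dimensions.
\end{proof}

\begin{cor}
There is a real polynomial $s$ in six variables such that $\cR$ is diffeomorphic to a connected component of
\[
\{(z,t)\in S^{3}\times\R\mid s(z,\cos t,\sin t)>0\}.
\]
\end{cor}

\begin{proof}
Take $s$ and $a$ as in Theorem \ref{thm:analytic}. The map $(z,t)\mapsto(z,t,-at-\log s)$ to $S^{3}\times S^{1}\times S^{1}$ is injective because $a$ is irrational. It carries each component of the set above diffeomorphically onto a non-compact leaf of $\cF$.
\end{proof}

\begin{rem}
Each of our exotic leaves is dense in an open set, and accumulates on a compact leaf. We do not know whether a small exotic $\R^{4}$ can be a proper leaf of a $C^{2}$ codimension one foliation of a closed manifold. Nor do we know whether every small exotic $\R^{4}$ is a leaf.
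\end{rem}

\section{Plan of the Proof}

The Reeb foliation is obtained from $D^{4}\times S^{1}$ by making the disks spiral towards the boundary. Suppose that we replace $D^{4}$ with a compact four manifold $X$ homotopy equivalent to a circle, and that before spiraling we tilt the leaves $X\times\{\theta\}$ by an irrational slope along that circle. The interior leaves then become copies of the interior of the universal cover $\widetilde{X}$. So we look for an $X$ for which
\[
\cR=\Int\widetilde{X}
\]
is an exotic $\R^{4}$. If $X$ embeds in $D^{4}$, this component can be inserted along a closed transversal of any foliation.

In Section \ref{sec:block} we construct a Liouville domain $E$, diffeomorphic to the complement of a disk in the four ball. Its boundary contains a Legendrian meridian $\mu$ of the disk and a Legendrian Whitehead double $v$ of a parallel copy of $\mu$. We also construct a second smooth filling $E'$ of $\partial E$, in which a certain Legendrian knot bounds a disk that it could not bound in a symplectic filling.

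In Section \ref{sec:floer} we prove that $E$ is never enclosed by a smooth homology ball with boundary $S^{3}$ inside a larger symplectic filling. If it were, naturality would make the contact invariant of $\partial E$ come from the Floer homology of $S^{3}$, and it would then evaluate non-trivially on $E'$. The Legendrian knot forces this evaluation to vanish.

In Section \ref{sec:periodic} we obtain $X$ from $E$ by gluing a neighborhood of $\mu$ to a neighborhood of $v$. Thus $\widetilde{X}$ is a chain
\[
\cdots\cup E_{-1}\cup E_{0}\cup E_{1}\cup\cdots
\]
in which each copy of $E$ kills the fundamental group of the previous one, as in a Casson handle. This makes $\cR$ homeomorphic to $\R^{4}$. The gluings can be performed with Weinstein handles, so every finite part of the chain is a symplectic filling, and Section \ref{sec:floer} shows that $\cR$ is exotic. Finally, Section \ref{sec:foliations} constructs the foliations.

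\section{Setting Up the Building Block}\label{sec:block}

\subsection{Framings and Band Sums}

Four manifolds will be smooth and oriented, with corners rounded when necessary. A \textbf{homology circle} is a compact four manifold $A$ with the integral homology of $S^{1}$. By duality $H_{1}(A,\partial A)=H_{2}(A,\partial A)=0$. Hence $\partial A$ is connected and
\begin{equation}\label{eq:circle}
H_{1}(\partial A)\longrightarrow H_{1}(A)\cong\Z\quad\text{is an isomorphism.}
\end{equation}

For a Legendrian knot $L$ with a chosen framing, let $\tw(L)$ be the contact framing minus the chosen framing. A Weinstein two handle is attached with the contact framing minus one \cite{We}, and a stabilization lowers $\tw$ by one. So whenever $\tw(L)\geq1$ we can attach a Weinstein handle with the chosen framing, after stabilizing $L$ if necessary.

Let $L_{1},L_{2}$ be disjoint framed knots in a three manifold, and let $\delta$ be an embedded arc between them whose interior misses both. Any band sum along $\delta$ inherits a framing, however the band is twisted. Indeed, two annuli representing the framings form a pair of pants together with the band, and we use this surface to frame the sum. We will need two elementary properties of this framing.

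\medskip
(B1) Suppose $L_{2}$ bounds a disk in the three manifold which induces its framing and whose interior misses $L_{1}\cup\delta$. Then the band sum is isotopic to $L_{1}$ as a framed knot.

(B2) Suppose $L_{1}$ and $L_{2}$ bound disjoint disks in a four manifold, inducing their framings. Then the union of these disks and the band, pushed into the interior, induces the framing of the band sum.
\medskip

The next lemma is the usual cusp connected sum, performed along an arc; see \cite{DR} for a general treatment.

\begin{lem}\label{lem:band}
If $L_{1},L_{2}$ are Legendrian, then some band sum along $\delta$ has a Legendrian representative $L$, in any given neighborhood of $L_{1}\cup\delta\cup L_{2}$, with
\[
\tw(L)=\tw(L_{1})+\tw(L_{2})+1.
\]
\end{lem}

\begin{proof}
After a $C^{0}$ small isotopy, $\delta$ is Legendrian and is not tangent to the knots at its endpoints. It then has a Darboux neighborhood in which the front of $L_{1}\cup L_{2}$ consists of two cusps facing each other, joined by the horizontal segment $\delta$. Replace the cusps with two parallel strands. No crossing is created, and the blackboard framing of the result is the framing inherited from the two blackboard framings. Each cusp contributes $-\frac12$ to the contact framing relative to the blackboard framing, and two cusps have been removed.
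\end{proof}

\subsection{The Domain $E$}

Let $F$ be the torus $\R^{2}/\Z^{2}$ minus the open disk of radius $\frac14$ centered at $(\frac12,\frac12)$. It contains the circles $x=\{q_{2}=0\}$ and $y=\{q_{1}=0\}$. Consider
\[
V=F\times D^{2},\qquad\omega=dp_{1}\wedge dq_{1}+dp_{2}\wedge dq_{2},
\]
where $q\in F$ and $p\in D^{2}$. Choose a vector field $u$ on $F$ which points outwards along $\partial F$, vanishes near $x\cup y$, and satisfies $\|Du\|<1$. The primitive
\[
\lambda=p\cdot dq-d\langle p,u\rangle
\]
has Liouville field $u\cdot\partial_{q}+(p-(Du)^{T}p)\cdot\partial_{p}$. This field points outwards along both $F\times\partial D^{2}$ and $\partial F\times D^{2}$, so $V$ is a Liouville domain.

The boundary $\partial V$ has a smooth open book, with binding and pages
\[
\beta=\partial F\times\{0\},\qquad P_{\vartheta}=\left(F\times\{e^{i\vartheta}\}\right)\cup\left(\partial F\times[0,1]e^{i\vartheta}\right).
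\]
Besides $\beta$, we consider the knots
\[
\mu=y\times\{(1,0)\}\subset P_{0},\qquad\alpha=x\times\{(0,1)\}\subset P_{\pi/2},\qquad\eta=x\times\{(0,-1)\}\subset P_{3\pi/2}.
\]
The form $\lambda$ vanishes on all four, so they are Legendrian. We frame them by the pages. Along $\mu,\alpha,\eta$ the contact planes contain $\partial_{\vartheta}$, so they are transverse to the pages. The knot $\beta$ bounds the Lagrangian surface $F\times\{0\}$, to which the Liouville field is tangent, so its Thurston-Bennequin number is $-\chi(F)$ \cite{Ch}. Therefore
\begin{equation}\label{eq:tw}
\tw(\mu)=\tw(\alpha)=\tw(\eta)=0,\qquad\tw(\beta)=1.
\end{equation}

As a smooth manifold, $V$ is a ball with two one handles. Their cocores are the products with $D^{2}$ of the arcs $\{q_{1}=\frac12\}$ and $\{q_{2}=\frac12\}$ in $F$. Each of $\alpha,\eta$ runs once over the first handle and misses the second, while $\mu$ runs once over the second and misses the first.

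Choose an arc $\delta\subset P_{\pi/2}$ from $\alpha$ to $\beta$, and let $b$ be the Legendrian band sum provided by Lemma \ref{lem:band}. It is disjoint from $\mu$ and $\eta$, and $\tw(b)=2$.

\begin{defn}
The Liouville domain $E$ is obtained from $V$ by attaching a Weinstein handle along a stabilization of $b$. Smoothly, this is a two handle along the framed knot $b$. We write $(Y,\xi)$ for the contact boundary of $E$.
\end{defn}

The knots $\mu$ and $\eta$ survive as framed Legendrian knots in $Y$. Let $\mu'$ be a Reeb push-off of $\mu$, and let $v$ be the Legendrian Whitehead double of $\mu'$. In the front projection of a thin standard neighborhood of $\mu'$, the knot $v$ consists of two parallel strands joined by a clasp with two positive crossings and two cusps. It is null-homotopic in this solid torus, and we give it the Seifert framing there. The front shows that
\begin{equation}\label{eq:twv}
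\tw(v)=2-1=1.
\end{equation}
For a framed knot $L$, we write $h_{L}$ for a smooth two handle attached along $L$ with its given framing.

\begin{lem}\label{lem:block}
The manifold $E$ is a homology circle, and $E\cup h_{\mu}$ is diffeomorphic to $B^{4}$. In the boundary of this ball, $v$ is an unknot with the zero framing.
\end{lem}

\begin{proof}
The group $H_{1}(V)$ is free on $x,y$, and $\beta$ is null-homologous. Hence $b$ represents $\pm x$, and $E$ is a homology circle.

Now attach $h_{\mu}$ before $h_{b}$. Since $\mu$ is framed by $P_{0}$, we can compress $P_{0}$ along $\mu$ inside $\partial(V\cup h_{\mu})$. The result is a disk bounded by $\beta$, which induces its framing and whose interior misses $\alpha\cup\delta$. By (B1), the knot $b$ is isotopic to $\alpha$ in $\partial(V\cup h_{\mu})$. The handles $h_{\mu}$ and $h_{\alpha}$ cancel the two one handles of $V$, leaving a ball.

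Finally, $\mu'$ bounds a parallel copy of the core of $h_{\mu}$ in the boundary of this ball, and that disk induces its contact framing. So $v$ is the untwisted Whitehead double of an unknot, with its Seifert framing.
\end{proof}

\subsection{A Second Filling}

The next construction is the familiar exchange of a dotted circle with a zero framed unknot \cite{GS}.

\begin{lem}\label{lem:second}
There are a homology circle $E'$ with oriented boundary $Y$ and a Legendrian knot $\zeta\subset(Y,\xi)$ with the following property. If $H$ is the cobordism given by a Weinstein handle along $\zeta$, then $E'\cup_{Y}H$ contains a smoothly embedded sphere of self-intersection $+1$.
\end{lem}

\begin{proof}
Let $V_{1}=V\cup h_{\eta}\cong S^{1}\times B^{3}$. Let $c\subset\partial V_{1}$ be the belt circle of $h_{\eta}$, framed so that surgery on it recovers $\partial V$. Then $Y$ is the result of surgery on the framed link $b\cup c\subset\partial V_{1}$.

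Both $\alpha$ and $\beta$ bound disks in $\partial V_{1}$ which induce their framings. The disk $D_{\beta}$ is obtained by compressing $P_{3\pi/2}$ along $\eta$. The disk $D_{\alpha}$ follows the annulus $x\times\{e^{i\vartheta}\mid\pi/2\leq\vartheta\leq3\pi/2\}$ until it reaches $h_{\eta}$, and is capped off with a parallel copy of the core. The interior of $D_{\alpha}$ misses $\beta\cup\delta$. By (B1), the framed knot $b$ is isotopic to $\beta$ in $\partial V_{1}$, and so it is a zero framed unknot there.

The circle $c$ bounds the cocore of $h_{\eta}$. It is therefore null-homologous in $V_{1}$, and hence in $\partial V_{1}$. It meets $D_{\alpha}$ once, and it meets $D_{\beta}$ twice with opposite signs. Thus its linking number with $b$ is $\pm1$.

Push a spanning disk of $b$ into $V_{1}$ and remove its tubular neighborhood. We obtain $V_{2}\cong V_{1}\natural(S^{1}\times B^{3})$, whose boundary is the result of surgery on $b$. Set $E'=V_{2}\cup h_{c}$, so that $\partial E'=Y$. In $H_{1}(V_{2})=H_{1}(V_{1})\oplus\Z$ the circle $c$ represents $(0,\pm1)$. Hence $E'$ is a homology circle.

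The framed push-offs of $\eta$ are meridians of $c$. In $E'$ they bound disjoint parallel copies of the cocore of $h_{c}$, and these disks induce the page framing. Take three Reeb push-offs of $\eta$ and join them into one Legendrian knot $\zeta$ by applying Lemma \ref{lem:band} twice. By (\ref{eq:tw}) we have $\tw(\zeta)=2$, and by (B2) the framing of $\zeta$ is induced by a disk in $E'$. The framing of the Weinstein handle exceeds that of the disk by one. The disk and the core of the handle form the required sphere.
\end{proof}

\section{The Contact Invariant and Separating Spheres}\label{sec:floer}

We use monopole Floer homology with $\Z/2$ coefficients, and all three manifolds and cobordisms in this section are connected. A cobordism $Z:Y_{0}\rightarrow Y_{1}$ can also be read as a cobordism from $-Y_{1}$ to $-Y_{0}$. For a spin-c structure $\spc$ on $Z$, we denote the corresponding map by
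\[
Z_{\spc}^{*}:\HM(-Y_{1},\spc|_{Y_{1}})\longrightarrow\HM(-Y_{0},\spc|_{Y_{0}}).
\]
A contact structure $\xi_{0}$ on $Y_{0}$ has an invariant $\cc(\xi_{0})\in\HM(-Y_{0},\spc_{\xi_{0}})$ \cite{KMOS}. A symplectic cobordism is \textbf{strong} if near each boundary component it is a symplectization of the contact structure there. We need three results.

\medskip
(F1) \textit{Naturality} \cite[Theorem 1]{Ec}. If $(Z,\omega)$ is a strong symplectic cobordism with concave end $(Y_{0},\xi_{0})$ and convex end $(Y_{1},\xi_{1})$, then $Z_{\spc_{\omega}}^{*}\cc(\xi_{1})=\cc(\xi_{0})$. As shown in the same paper, this implies that a strongly fillable contact structure has non-zero invariant.

(F2) \textit{The composition law} \cite[Sections 3.4 and 26.1]{KM}. If $Z$ consists of $Z_{1}$ followed by $Z_{2}$, then $(Z_{1})_{\spc_{1}}^{*}(Z_{2})_{\spc_{2}}^{*}$ is the sum of the maps $Z_{\spc}^{*}$ over the $\spc$ that restrict to $\spc_{1}$ and $\spc_{2}$. When the pieces meet along $S^{3}$ there is exactly one such $\spc$.

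(F3) A cobordism from $S^{3}$ to $S^{3}$ with $b^{+}>0$ induces the zero map in every spin-c structure. An integral homology cobordism from $S^{3}$ to $S^{3}$ induces an isomorphism.
\medskip

To see (F3), recall that $i_{*}:\overline{HM}_{\bullet}(S^{3})\rightarrow\HM(S^{3})$ is onto and commutes with cobordism maps. The map on $\overline{HM}_{\bullet}$ vanishes in the first case \cite[Proposition 3.5.2]{KM} and is an isomorphism of degree zero in the second \cite[Section 39.1]{KM}. A surjection of degree zero from $\HM(S^{3})$ to itself is injective, since each graded piece is finite dimensional.

\begin{thm}\label{thm:noball}
Let $(W,\omega)$ be a connected strong filling of a connected contact manifold. Suppose that $E$, with a positive constant multiple of its symplectic form, is symplectically embedded in $\Int W$. Then there is no compact smooth submanifold $B\subset\Int W$, with the integral homology of a point and with boundary $S^{3}$, such that $E\subset\Int B$.
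\end{thm}

\begin{proof}
Remove an open ball from the manifold $E'$ of Lemma \ref{lem:second} to obtain a cobordism $A:S^{3}\rightarrow Y$. Since $H^{2}(A)=0$, it has a unique spin-c structure. The restriction of this structure to $Y$ has $c_{1}=0$. So does $\spc_{\xi}$, which extends over the homology circle $E$. By (\ref{eq:circle}) the group $H^{2}(Y)\cong\Z$ has no torsion, so the two spin-c structures agree. We therefore have an element
\[
A^{*}\cc(\xi)\in\HM(-S^{3}),
\]
which we will compute in two ways.

First let $H$ be the Weinstein cobordism of Lemma \ref{lem:second}, and let $\xi_{\zeta}$ be the contact structure on its convex end. By (F1) and (F2), the element $A^{*}\cc(\xi)$ is a sum of terms $(A\cup H)_{\spc}^{*}\cc(\xi_{\zeta})$. A tubular neighborhood of the sphere of square $+1$ is a punctured $\mathbb{CP}^{2}$, and after an isotopy of $E'\cup H$ we may assume that it contains the deleted ball. Then $A\cup H$ begins with a twice punctured $\mathbb{CP}^{2}$, which is a cobordism from $S^{3}$ to $S^{3}$ with $b^{+}=1$. Every term vanishes by (F2) and (F3), so
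\begin{equation}\label{eq:vanish}
A^{*}\cc(\xi)=0.
\end{equation}

Now suppose that $B$ exists. The manifold $Z=W\setminus\Int E$ is a strong symplectic cobordism from $(Y,\xi)$ to the contact boundary $(\partial W,\xi_{W})$. The sphere $\partial B$ cuts it smoothly into
\[
Z_{1}=B\setminus\Int E:Y\rightarrow S^{3},\qquad Z_{2}=W\setminus\Int B:S^{3}\rightarrow\partial W.
\]
Let $\spc_{1},\spc_{2}$ be the restrictions of $\spc_{\omega}$. By (F1) and (F2),
\[
\cc(\xi)=(Z_{1})_{\spc_{1}}^{*}(e),\qquad\text{where}\quad e=(Z_{2})_{\spc_{2}}^{*}\cc(\xi_{W})\in\HM(-S^{3}).
\]
Since $E$ is a strong filling we have $\cc(\xi)\neq0$, and hence $e\neq0$.

We claim that $A\cup Z_{1}$ is an integral homology cobordism. Cap off the three sphere in $\partial Z_{1}$ with a ball and call the result $C$. Since $E\cup C$ is a homology four sphere, the Mayer-Vietoris sequence and (\ref{eq:circle}) show that $H_{1}(C)=0$ and that $H_{2}(Y)\rightarrow H_{2}(C)$ is an isomorphism. The same sequence for $E'\cup C$, together with (\ref{eq:circle}) for $E'$, gives $H_{1}(E'\cup C)=H_{2}(E'\cup C)=0$. This proves the claim.

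In particular $A\cup Z_{1}$ has a unique spin-c structure. By (F2) and (F3),
\[
A^{*}\cc(\xi)=(A\cup Z_{1})^{*}(e)\neq0,
\]
which contradicts (\ref{eq:vanish}).
\end{proof}

\begin{rem}
The sphere $\partial B$ is not assumed to be compatible with $\omega$ in any way, and $Z$ need not be exact. For example, no rescaling of $E$ embeds symplectically in the standard $\R^{4}$, although $E$ embeds there smoothly by Lemma \ref{lem:block}. In our application $Z$ will be exact.
\end{rem}

\section{Closing Up the Block}\label{sec:periodic}

\subsection{The Homotopy Circle $X$}

Attach a Weinstein one handle to $E$, with one foot next to $\mu$ and the other next to $v$. Join the two knots to these feet by short arcs, and continue the arcs straight across the handle. Let $r$ be the Legendrian band sum of $\mu$ and $v$ along the resulting arc. By (\ref{eq:tw}), (\ref{eq:twv}) and Lemma \ref{lem:band} we have $\tw(r)=2$.

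\begin{defn}
The Liouville domain $X$ is the union of $E$, this one handle, and a Weinstein two handle along a stabilization of $r$.
\end{defn}

Smoothly, the two new handles combine into a round handle $S^{1}\times D^{2}\times[0,1]$ joining the framed knots $\mu$ and $v$. Indeed, cutting $S^{1}$ into two arcs splits such a round handle into a one handle and a two handle along the framed band sum. Twists in the band can be absorbed by rotating a foot of the one handle. They affect only the relative orientation of $\mu$ and $v$, which will play no role.

Collapsing the interval $[0,1]$ gives the description that we will use most often. Let $T^{+}$ and $T^{-}$ be thin disjoint tubular neighborhoods of $\mu$ and $v$ in $Y$. Then $X$ is obtained from $E$ by a gluing
\[
\phi:T^{+}\longrightarrow T^{-}
\]
which reverses orientation and matches the framings.

\begin{lem}\label{lem:double}
The product $X\times[0,1]$ is diffeomorphic to $S^{1}\times B^{4}$. Consequently:

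a) $X$ is homotopy equivalent to a circle.

b) The double of $X$ is $S^{3}\times S^{1}$, and the inclusion of either half induces an isomorphism of fundamental groups.

c) $X$ embeds smoothly in the interior of $D^{4}$.
\end{lem}

\begin{proof}
We follow Mazur's argument \cite{Ma}. The manifold $X\times[0,1]$ has one zero handle, three one handles and the two handles $h_{b},h_{r}$. The one handles give free generators $x,y,w$, where $w$ comes from the new one. The attaching circles now lie in a four manifold, where homotopic embedded circles are isotopic.

Since $v$ is null-homotopic in $\partial V$, the circle $r$ is homotopic to $y^{\pm1}$. So $h_{r}$ cancels the one handle corresponding to $y$. The circle $\beta$ represents a commutator of $x$ and $y$, so after this cancellation $b$ is homotopic to $x^{\pm1}$. Then $h_{b}$ cancels a second one handle, and $S^{1}\times B^{4}$ remains.

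Statements a) and b) follow, because the double of $X$ is $\partial(X\times[0,1])$. For c), choose a circle in the interior of the second half which generates the fundamental group. It is isotopic in $S^{3}\times S^{1}$ to $\{z\}\times S^{1}$. Surgery on it gives $S^{4}$, which still contains the first half as a proper compact subset.
\end{proof}

\subsection{The Universal Cover}

By Lemma \ref{lem:double}, the universal cover $\widetilde{X}$ is the infinite cyclic cover dual to the solid torus $T^{+}=T^{-}$. It is a union of copies $E_{i}$ of $E$, for $i\in\Z$, with $T_{i}^{+}$ glued to $T_{i+1}^{-}$. For an interval $I$, let $E_{I}$ be the union of the $E_{i}$ with $i\in I$. We define
\[
\cR=\Int\widetilde{X}.
\]
By Lemma \ref{lem:double}, the manifold $\cR$ is contractible, and it is an open subset of $S^{3}\times\R\cong\R^{4}\setminus\{0\}$.

\begin{lem}\label{lem:chain}
For integers $m\leq n$, attaching a two handle to $E_{[m,n]}$ along the framed knot $\mu_{n}$ gives $B^{4}$. The boundary of $E_{[m,n]}$ is connected, and $\mu_{n}$ normally generates both $\pi_{1}(E_{[m,n]})$ and $\pi_{1}(\partial E_{[m,n]})$.
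\end{lem}

\begin{proof}
By Lemma \ref{lem:block}, the union $E_{n}\cup h_{\mu_{n}}$ is a ball in which $T_{n}^{-}$ is the neighborhood of a zero framed unknot. If $m<n$, gluing this ball to $E_{[m,n-1]}$ is therefore the same as attaching $h_{\mu_{n-1}}$. The first statement follows by induction, and it implies the statement about $\pi_{1}(E_{[m,n]})$.

It also shows that the exterior of $\mu_{n}$ in $\partial E_{[m,n]}$ is the exterior of a knot in $S^{3}$, whose meridian is the framed push-off of $\mu_{n}$. A knot group is normally generated by a meridian, and this knot group maps onto $\pi_{1}(\partial E_{[m,n]})$.
\end{proof}

\begin{prop}\label{prop:homeo}
The manifold $\cR$ is homeomorphic to $\R^{4}$.
\end{prop}

\begin{proof}
By Freedman \cite[Corollary 1.2]{Fr}, a contractible smooth open four manifold which is simply connected at infinity is homeomorphic to $\R^{4}$. So it suffices to enlarge any compact set $K\subset\cR$ to a compact set whose complement is connected and simply connected.

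Choose $n$ so that $K$ lies in the interior of the compact manifold $G=E_{[-n,n]}$. Let $K'$ be $G$ minus an open collar of $\partial G$, thin enough that $K\subset K'$. Then $\cR\setminus K'$ is the interior of $\widetilde{X}\setminus K'$, and so it is homotopy equivalent to
\[
E_{(-\infty,-n-1]}\ \cup\ \partial G\ \cup\ E_{[n+1,\infty)}.
\]
These three pieces are connected, and the outer ones meet the middle one in solid tori. By van Kampen's theorem, it is enough to show that the fundamental group of each piece has trivial image in that of the union.

For $k>n$, the group $\pi_{1}(E_{[n+1,k]})$ is normally generated by $\mu_{k}$. This curve is identified with $v_{k+1}$, which is null-homotopic in $E_{k+1}$. So the right piece is simply connected. The group of the middle piece is normally generated by $\mu_{n}$, which lies in the right piece, so its image is trivial. Finally, the group of the left piece is normally generated by $\mu_{-n-1}$, which lies in the middle piece.
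\end{proof}

\begin{prop}\label{prop:exotic}
There is a compact subset of $\cR$ which is not enclosed by any smoothly embedded three sphere. In particular, $\cR$ is a small exotic $\R^{4}$.
\end{prop}

\begin{proof}
Let $K\subset\Int E_{0}$ be the image of $E_{0}$ under its Liouville flow for some negative time. It is symplectomorphic to a rescaling of $E$.

Suppose that a smooth three sphere bounds a compact region $B\subset\cR$ with $K\subset\Int B$. Since $\cR$ is contractible, the Mayer-Vietoris sequence gives $H_{1}(B)=H_{2}(B)=0$. Duality then shows that $B$ has the homology of a point. By compactness, $B$ lies in the interior of $W=E_{[-n,n]}$ for some $n$.

Now $W$ is obtained from $2n+1$ disjoint copies of $E$ by attaching, between consecutive copies, the same pair of Weinstein handles that we used to define $X$. This description holds up to a diffeomorphism which is the identity on $K$, since all the modifications take place in thin collars of the boundaries. Thus $W$ is a Liouville domain containing $K$ symplectically in its interior. Its boundary is connected by Lemma \ref{lem:chain}, so $B$ contradicts Theorem \ref{thm:noball}.

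In the standard $\R^{4}$ every compact set is enclosed by a round sphere, which proves the last statement.
\end{proof}

\subsection{A Standard Partner}

The following proposition is needed only for the foliation $\cF'$ of Theorem \ref{thm:analytic}.

\begin{prop}\label{prop:partner}
There is a compact four manifold $X'$ with $\partial X'=\partial X$ such that:

a) $X'\times[0,1]$ is diffeomorphic to $S^{1}\times B^{4}$.

b) The interior of the universal cover of $X'$ is diffeomorphic to the standard $\R^{4}$.

c) The identity map of the boundary extends to a homeomorphism $X\rightarrow X'$.
\end{prop}

\begin{proof}
In $S^{3}=\partial(E\cup h_{\mu})$ consider the link formed by the unknot $v$ and the belt circle $J$ of $h_{\mu}$. Its exterior is $Q=Y\setminus\Int(T^{+}\cup T^{-})$. Its linking number is zero, because $v$ is null-homotopic in $Y\setminus T^{+}$.

Write $m_{J},\ell_{J},m_{v},\ell_{v}$ for the meridians and Seifert longitudes of this link. On $\partial T^{+}$ the framing curve is $m_{J}$, and $\ell_{J}$ bounds a disk in $T^{+}$. So $\partial X$ is obtained by gluing the two boundary tori of $Q$ by $\phi$, where
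\[
\phi(m_{J})=\pm\ell_{v},\qquad\phi(\ell_{J})=\pm m_{v}.
\]

We now exchange the roles of $J$ and $v$. Let $P\cong S^{1}\times B^{3}$ be the exterior in $B^{4}$ of a standard disk bounded by $v$. Its boundary is the union of $Q$ and two solid tori. One of them, $U^{-}$, is the tubular neighborhood of $J$. The other, $U^{+}$, is a neighborhood of $S^{1}\times\{\mathrm{pt}\}$, and $\ell_{v}$ bounds a disk in it. Since $\phi^{-1}(\ell_{v})=\pm m_{J}$, the map $\phi^{-1}$ on the boundary tori extends to a diffeomorphism $U^{+}\rightarrow U^{-}$. Let $X'$ be the result of gluing $P$ to itself by this map. Then $\partial X'=\partial X$.

a) The knot $J$ is null-homotopic in $P$, because its linking number with $v$ is zero. Hence $X'$ consists of a zero handle, two one handles, and a two handle whose attaching circle is homotopic to the generator of $\pi_{1}(P)$. In $X'\times[0,1]$ this two handle cancels, as in Lemma \ref{lem:double}.

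b) The universal cover is a chain of copies of $P$. The pair $(P,U^{+})$ is diffeomorphic to $(U^{+}\times[0,1],U^{+}\times\{0\})$, so gluing $P$ to another manifold along $U^{+}$ does not change that manifold. By induction, each finite part of the chain is diffeomorphic to $S^{1}\times B^{3}$.

It follows that every compact subset of the interior of the cover lies in a compact tubular neighborhood of a circle. Since the cover is a simply connected four manifold, an ambient isotopy moves this neighborhood into a coordinate ball. The interior is therefore an increasing union of smooth closed balls, each in the interior of the next. By the disk theorem the region between consecutive balls is $S^{3}\times[0,1]$, so the union is the standard $\R^{4}$.

c) Both $X$ and $X'$ are homotopy circles. Generators of their first cohomology groups restrict, up to sign, to the same non-zero class on the boundary, namely the dual of the glued torus. Thus the identity of the boundary extends to a homotopy equivalence $X\rightarrow X'$. By \cite[Theorem 11.5]{FQ}, a homotopy equivalence of compact aspherical four manifolds with poly-(finite or cyclic) fundamental groups, which is a homeomorphism on the boundary, is homotopic relative to the boundary to a homeomorphism.
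\end{proof}

\section{Constructing the Foliations}\label{sec:foliations}

\subsection{Leaves of a Closed Form}

Throughout this section $a$ is a fixed irrational number. We will recognize the leaves by means of the following lemma.

\begin{lem}\label{lem:leaves}
Let $U$ be a connected manifold, let $t:U\rightarrow S^{1}$ be a smooth map inducing an isomorphism of fundamental groups, and let $h:U\rightarrow\R$ be any smooth function. Then every leaf of the foliation of $U\times S^{1}$ defined by $d\theta+a\,dt+dh$ is diffeomorphic to the universal cover of $U$.
\end{lem}

\begin{proof}
The form is a flat connection on the trivial circle bundle over $U$. Its holonomy around a generator of $\pi_{1}(U)$ is the rotation through $\pm2\pi a$, which has no periodic points. So each leaf is the covering space of $U$ corresponding to the trivial subgroup.
\end{proof}

\subsection{Inserting an Exotic Component}

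We use Reeb's turbulization, with $\partial X\times S^{1}$ in place of $S^{3}\times S^{1}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:exotic} shows that $\cR$ is a small exotic $\R^{4}$.

A codimension one foliation of a closed manifold has an embedded closed transversal. A thin tubular neighborhood of it is a $D^{4}$ bundle over the circle whose fibers lie in leaves. If this bundle is not orientable, replace the transversal with an embedded curve which runs twice around the bundle, transversely to the fibers. In either case we obtain a neighborhood $D^{4}\times S^{1}$ on which $\cF$ is defined by $d\theta$.

Embed $X$ in $\Int D^{4}$ using Lemma \ref{lem:double}, and choose a smooth homotopy equivalence $t:X\rightarrow S^{1}$. Let $\sigma\in[-1,1]$ be the coordinate of a bicollar of $\partial X$ in $\Int D^{4}$, negative inside $X$. Choose smooth functions $f(\sigma)$ and $g(\sigma)$ such that:

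$\bullet$ $f$ vanishes to infinite order at $0$, is positive elsewhere, and equals $1$ for $|\sigma|\geq\frac12$.

$\bullet$ $g(0)=1$, and $g$ vanishes for $|\sigma|\geq\frac12$.

\noindent Extend them by $f=1$ and $g=0$ outside the bicollar, and define
\[
\Omega=\begin{cases}
f\,(d\theta+a\,dt)+g\,d\sigma & \text{on }X\times S^{1},\\
f\,d\theta+g\,d\sigma & \text{on }(D^{4}\setminus\Int X)\times S^{1}.
\end{cases}
\]
This form is smooth, because $f\,dt$ vanishes to infinite order along $\partial X$. It equals $d\theta$ near $\partial D^{4}\times S^{1}$. It is nowhere zero, since $\Omega(\partial_{\theta})=f$, and $\Omega=d\sigma$ where $f=0$.

Where $f\neq0$, the form $\Omega/f$ is closed. Hence $\Omega\wedge d\Omega=0$ on a dense set, and so everywhere. Together with the part of $\cF$ outside $D^{4}\times S^{1}$, the form $\Omega$ therefore defines a $C^{\infty}$ foliation. For $0<\epsilon\leq1$ the forms $(1-\epsilon)\Omega+\epsilon\,d\theta$ are positive on $\partial_{\theta}$, so the homotopy class of the plane field has not changed.

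The hypersurface $\partial X\times S^{1}$ is a leaf, and so the open set $\Int X\times S^{1}$ is a union of leaves. On this set
\[
\Omega/f=d\theta+a\,dt+dh,
\]
where $h=\int_{-1}^{\sigma}g/f$ on the collar and $h=0$ on the rest of $\Int X$. By Lemma \ref{lem:leaves}, every leaf in it is diffeomorphic to $\Int\widetilde{X}=\cR$.
\end{proof}

\subsection{The Analytic Foliations}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
Identify the double of $X$ with $N=S^{3}\times S^{1}$. Choose a smooth function on $N$ which is positive on the interior of one half, negative on the interior of the other, and has $0$ as a regular value. Approximate it in the $C^{1}$ topology by a polynomial $s$. If the approximation is close enough, $0$ remains a regular value along the linear interpolation between the two functions, so their zero sets are ambient isotopic. After adjusting the identification, the two halves are exactly $\{s\geq0\}$ and $\{s\leq0\}$. Using Proposition \ref{prop:partner}, choose $s'$ in the same way for the double of $X'$.

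The analytic form $\Omega=s\,(d\theta+a\,dt)+ds$ is nowhere zero, since $\Omega(\partial_{\theta})=s$ and $ds\neq0$ along $\{s=0\}$. It is integrable, because
\[
d\Omega=ds\wedge(d\theta+a\,dt)=\Omega\wedge(d\theta+a\,dt).
\]
The connected hypersurface $\{s=0\}\times S^{1}$ is a compact leaf. On its complement the foliation is defined by
\[
\Omega/s=d\theta+a\,dt+d\log|s|.
\]
By Lemmas \ref{lem:double} and \ref{lem:leaves}, every leaf there is diffeomorphic to $\cR$. The same reasoning applies to $\Omega'$, whose non-compact leaves are standard by Proposition \ref{prop:partner}. This proves a) and b).

For c), add an external collar to both $X$ and $X'$, so that the homeomorphism of Proposition \ref{prop:partner} becomes the identity on a collar. Doubling it gives a homeomorphism $\Phi:N\rightarrow N$ such that $s'\circ\Phi$ has the same sign as $s$, and such that $\Phi$ is a diffeomorphism near $\{s=0\}$. We may assume that $\Phi$ acts as the identity on $H^{1}(N)$. If it does not, compose it with $(z,t)\mapsto(z,-t)$ and change $s'$ accordingly. Then $t\circ\Phi-t$ lifts to a continuous function $k:N\rightarrow\R$.

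Near their common zero set, $s$ and $s'\circ\Phi$ are smooth and have $0$ as a regular value. Their quotient $s/(s'\circ\Phi)$ therefore extends to a positive continuous function $\rho$ on $N$. Define a homeomorphism of $N\times S^{1}$ by
\[
\Psi(n,\theta)=\bigl(\Phi(n),\ \theta-a\,k(n)+\log\rho(n)\bigr).
\]
It maps the compact leaf of $\cF$ to that of $\cF'$. Away from these leaves, it pulls back the locally defined function $\theta+at+\log|s'|$ to $\theta+at+\log|s|$, up to an additive constant. The level sets of these functions are the plaques of the two foliations, so $\Psi$ carries the leaves of $\cF$ to the leaves of $\cF'$.
\end{proof}

\end{document}
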